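\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\dual}{^{\vee}}
\newcommand{\virt}{^{\mathrm{vir}}}
\newcommand{\prim}{_{\mathrm{prim}}}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Lie}{Lie}

\title{A Lefschetz theorem for Gromov--Witten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the all genus Gromov--Witten theory of any smooth projective variety of dimension $n\ge3$ is determined, up to isomorphism, by the classes whose insertions have degree less than $n$. For the zero locus of a section of an ample bundle, the cycles of stable maps with fields, paired with ambient classes only, determine the full theory, including all primitive and odd insertions. If the ambient classes are tautological, then so are all the others. The proof uses the Hodge--Riemann relations and makes no assumption on monodromy.
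\end{abstract}

\maketitle

\section{Introduction}

The hyperplane property computes the Gromov--Witten invariants of a hypersurface on the moduli of stable maps to the ambient space. It is due to Kontsevich \cite{Ko} in genus zero and to Li--Zinger \cite{LZ} in genus one. For the quintic threefold, Chang and Li \cite{CL} found a replacement valid in every genus, by applying cosection localization \cite{KL} to stable maps with $p$-fields. Their theorem now holds for the smooth zero locus of any regular section \cite{CJW,Pi}, and it underlies the all genus results on the quintic in \cite{CGL,GJR}.

A computation on the ambient space only allows insertions that are restricted from that space. It misses the vanishing cohomology, which is usually most of the cohomology of the zero locus. Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ} recovered the missing insertions for complete intersections in projective space, using that the monodromy group is, with two exceptions, the full orthogonal or symplectic group.

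We show that the missing insertions can always be recovered. The reason has nothing to do with monodromy, or with the presence of an ambient space, and the result holds for every smooth projective variety.

Let $X$ be a connected smooth complex projective variety of dimension $n\ge1$. For $2g-2+m>0$, its Gromov--Witten classes are the maps
$$\Omega^X_{g,m,\beta}:H^*(X)^{\otimes m}\longrightarrow H^*(\bM_{g,m}),\qquad
x\longmapsto\rho_*\bigl(\ev^*x\cap[\bM_{g,m}(X,\beta)]\virt\bigr),$$
where $\rho$ forgets the map and stabilizes the curve.

\begin{defi}\label{def-S}
A subspace $S\subset H^*(X)$ is a Lefschetz subspace if
\begin{enumerate}
\item it is stable under complex conjugation, and $S=\bigoplus (S\cap H^{p,q}(X))$;
\item it contains $1$ and an ample class;
\item the subring it generates contains $H^k(X)$ for all $k<n$.
\end{enumerate}
\end{defi}

For $n\ge3$, the space $H^{<n}(X)$ is a Lefschetz subspace. For a curve, a surface with $b_1=0$, or a complete intersection in projective space, so is the span of $1$ and one ample class. We put $S^2=S\cap H^2(X)$, and for $d\in(S^2)\dual$ we form the finite sum
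$$\Omega^X_{g,m,d}=\sum_{\beta|_{S^2}=d}\Omega^X_{g,m,\beta}.$$

\begin{theo}\label{main}
Let $X$ and $X'$ be of dimension $n$, with Lefschetz subspaces $S$ and $S'$. Let $\phi:S\to S'$ be a degree preserving linear isomorphism with $\phi(1)=1$, and use it to identify $(S^2)\dual$ with $(S'^2)\dual$. Suppose that
\begin{equation}\label{hyp}
\Omega^X_{g,m,d}(x)=\Omega^{X'}_{g,m,d}(\phi x)\qquad\text{for all $g$, $m$, $d$ and all }x\in S^{\otimes m}.
\end{equation}
Then $\phi$ extends to an isomorphism of graded rings $\Phi:H^*(X)\to H^*(X')$ such that, identifying curve classes through $\Phi$,
$$\Omega^X_{g,m,\beta}(x)=\Omega^{X'}_{g,m,\beta}(\Phi x)\qquad\text{for all $g$, $m$, $\beta$ and all }x\in H^*(X)^{\otimes m}.$$
\end{theo}

We do not assume that $\phi$ respects the Hodge structures, or that $X$ and $X'$ have the same Betti numbers.

We apply this to $p$-fields. Let $E$ be an ample bundle of rank $r$ on a smooth projective variety $Y$, with a regular section whose zero locus $X$ is smooth of positive dimension. The moduli $\bM_{g,m}(Y,\gamma)^p$ parameterizes stable maps $u:C\to Y$ of class $\gamma$ with a field $p\in H^0(C,u^*E\dual\otimes\omega_C)$. The section of $E$ gives a cosection $\sigma$ and a localized virtual cycle. We push this cycle forward to $\bM_{g,m}(Y,\gamma)$ and set
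\begin{equation}\label{pfield}
\Omega^p_{g,m,\gamma}(y)=(-1)^{r(1-g)+c_1(E)\cdot\gamma}\,
\rho_*\bigl(\ev^*y\cap[\bM_{g,m}(Y,\gamma)^p]\virt_\sigma\bigr)
\end{equation}
for $y\in H^*(Y)^{\otimes m}$.

\begin{coro}\label{cor-p}
The classes \eqref{pfield} determine the ring $H^*(X)$ and all Gromov--Witten classes of $X$, with arbitrary insertions, up to isomorphism.
\end{coro}

Levine and Pandharipande \cite{LP} conjectured that Gromov--Witten classes are tautological in cohomology; see \cite{ABPZ,MR} for the form with arbitrary insertions and the known cases. The conjecture predicts the vanishing of every class of odd degree or of type $(p,q)$ with $p\ne q$, and only transcendental insertions can produce such classes. Our second result removes the primitive middle cohomology from the problem.

\begin{theo}\label{taut}
Let $S$ be a Lefschetz subspace of $X$. If $\Omega^X_{g,m,d}(x)$ is tautological for all $g,m,d$ and all $x\in S^{\otimes m}$, then every Gromov--Witten class of $X$ is tautological.
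\end{theo}

For instance, divisor insertions suffice for threefolds with $b_1=0$ and for fourfolds with $b_1=b_3=0$. Theorem \ref{taut} is a reduction. We do not prove the conjecture itself, and we do not evaluate the classes with insertions from $S$.

We outline the proof. Let $P\subset H^n(X)$ be the orthogonal complement of the ring generated by $S$. The Gromov--Witten classes define a family of tensors on $P$. By restricting the known classes to boundary strata, we compute every complete contraction of these tensors. Complete contractions do not determine tensors in general, since a nonzero family can have all contractions zero. Here, however, the tensors come from morphisms of Hodge structures, and $P$ is polarized. Therefore the square norm of each tensor is one of the contractions, and finite packets of tensors have closed orbits under the isometry group of $P$. Closed orbits are separated by invariants. The same argument shows that the symmetry group of the theory is reductive, and finds its invariant tensors (Theorem \ref{group}).

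The idea of exchanging primitive insertions for nodes is taken from \cite{ABPZ}, which is the closest earlier work. There, monodromy forces the tensors to be combinations of products of the Poincar\'e pairing, and this yields an explicit algorithm. Hu \cite{Hu} used monodromy earlier in genus zero, and Maulik--Ranganathan \cite{MR} treated vanishing cohomology in normal crossings degenerations. Our theorems apply equally to rigid varieties, and to the cubic surfaces and even dimensional intersections of two quadrics excluded from \cite[Theorem A]{ABPZ}. Lemma \ref{products} is a version for classes of the first reconstruction theorem of Kontsevich--Manin \cite{KM}. Testing tautological classes by their K\"unneth components on the boundary is due to Graber--Pandharipande \cite{GP}. The invariant theory we need has close counterparts in the study of tensor networks, by Szegedy \cite{Sz}, Schrijver \cite{Sc}, Regts \cite{Re}, Young \cite{Yo} and Cai--Young \cite{CY}. What we add is that Hodge theory supplies the required reality condition for every Gromov--Witten theory.

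\medskip
\noindent
{\bf Conventions}. Cohomology has complex coefficients, and tautological means lying in the complex span of the tautological ring. We view a curve class as an element of $H^2(X)\dual$, summing over integral classes with the same image. We put $\Omega_{g,m,\beta}=0$ if $\beta$ is neither zero nor effective. We write $\eta(x,y)=\int_Xx\cup y$, and $\Delta\in H^*(X)^{\otimes2}$ for the class of the diagonal, which is the inverse of $\eta$. Cohomology classes are permuted by the Koszul rule. We drop the superscript $X$, and use primes for objects attached to $X'$.

\section{Gromov--Witten classes of graphs}

In this section we show that the classes with insertions from $S$ control all graphs whose edges carry only primitive cohomology.

\subsection{The axioms}

Let $\Gamma$ be a stable graph, possibly disconnected, with vertex set $V$, edge set $\mathsf E$ and $m$ legs. Each vertex $v$ has a genus $g_v$ and a valence $m_v$, with $2g_v-2+m_v>0$. For $\bd=(d_v)\in((S^2)\dual)^V$ and $x\in H^*(X)^{\otimes m}$, we define
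\begin{equation}\label{graph}
\Omega_{\Gamma,\bd}(x)=\Bigl(\bigotimes_{v}\Omega_{g_v,m_v,d_v}\Bigr)\bigl(x\otimes\Delta^{\otimes\mathsf E}\bigr)
\in\bigotimes_vH^*(\bM_{g_v,m_v}).
\end{equation}
Here $x$ is placed on the legs and a copy of $\Delta$ on each edge. For connected $\Gamma$ of genus $g$, we let $\xi_\Gamma:\prod_v\bM_{g_v,m_v}\to\bM_{g,m}$ be the gluing map. We let $\pi$ denote a map forgetting markings.

We use the following standard properties \cite{KM,BM,Be}.
\begin{enumerate}
\item[(G1)] $\Omega_{g,m,\beta}$ is equivariant under permutations of the markings.
\item[(G2)] For connected $\Gamma$, we have $\xi_\Gamma^*\Omega_{g,m,d}(x)=\sum_{\sum d_v=d}\Omega_{\Gamma,\bd}(x)$.
\item[(G3)] For $D\in H^2(X)$, we have $\pi_*\Omega_{g,m+1,\beta}(x\otimes D)=\beta(D)\,\Omega_{g,m,\beta}(x)$.
\item[(G4)] $\Omega_{0,m,0}(x_1\otimes\cdots\otimes x_m)=\bigl(\int_Xx_1\cdots x_m\bigr)\cdot1$.
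\item[(G5)] $\Omega_{g,m,\beta}$ is induced by an algebraic cycle on $X^m\times\bM_{g,m}$. Hence it commutes with complex conjugation, and it shifts Hodge types by $(s,s)$ for an integer $s$.
\end{enumerate}
Only finitely many effective classes have bounded degree with respect to an ample class. Since $S^2$ contains an ample class, the sum in (G2) is finite, and $\beta=0$ is the only class contributing to $d=0$.

\begin{defi}
A system of graded subspaces $R_{g,m}\subset H^*(\bM_{g,m})$ is closed if it is stable under permutations of the markings and satisfies
$$\pi_*R_{g,m+1}\subset R_{g,m},\qquad
\xi_\Gamma^*R_{g,m}\subset R_\Gamma:=\bigotimes_vR_{g_v,m_v}.$$
\end{defi}

The tautological rings form a closed system, by \cite[Appendix A]{GP}. We will treat two situations in parallel.
\begin{enumerate}
\item[(I)] We are given $X'$, $S'$ and $\phi$ as in Theorem \ref{main}, satisfying \eqref{hyp}.
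\item[(II)] We are given a closed system $R$ with $\Omega_{g,m,d}(S^{\otimes m})\subset R_{g,m}$ for all $g,m,d$.
\end{enumerate}

\subsection{The primitive complement}

We fix an ample class $\omega\in S$, and let $H^n\prim\subset H^n(X)$ be the kernel of multiplication by $\omega$. On any real Hodge structure we define an antilinear bijection $J$ by
$$Jx=C\bar x,\qquad C=i^{\,p-q}\ \text{ on }H^{p,q}.$$
On $H^n(X)$ we have $J^2=(-1)^n$ and $\eta(Jx,Jy)=\overline{\eta(x,y)}$. By the Hodge--Riemann relations \cite[Theorem 6.32]{Vo},
\begin{equation}\label{HR}
h(x,y)=\epsilon\,\eta(x,Jy),\qquad\epsilon=(-1)^{n(n+1)/2},
\end{equation}
is a positive definite Hermitian form on $H^n\prim$. It satisfies $h(Jx,Jy)=\overline{h(x,y)}$.

Let $A$ be the subring generated by $S$, and let $P$ be its orthogonal complement for $\eta$.

\begin{lemm}\label{decomp}
We have $H^*(X)=A\oplus P$. The space $P$ is contained in $H^n\prim$ and is stable under $J$.
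\end{lemm}

\begin{proof}
By Definition \ref{def-S} and the hard Lefschetz theorem, $A$ contains $H^k(X)$ for all $k\ne n$, and it contains $\omega H^{n-2}(X)$. The Lefschetz decomposition $H^n(X)=\omega H^{n-2}(X)\oplus H^n\prim$ is orthogonal. Hence
$$A\cap H^n(X)=\omega H^{n-2}(X)\oplus A_0,\qquad A_0=A\cap H^n\prim,$$
and $P$ is the $\eta$-orthogonal complement of $A_0$ in $H^n\prim$. Since $S$ is stable under $J$, so are $A$ and $A_0$. By \eqref{HR}, $P$ is then also the $h$-orthogonal complement of $A_0$. The assertions follow.
\end{proof}

In particular $\eta$ is nondegenerate on $A$ and on $P$. We write $\Delta=\Delta_A+\Delta_P$, where the summands are the inverses of the two restrictions of $\eta$.

\subsection{Separating the vertices}

\begin{lemm}\label{separate}
Let $x\in S^{\otimes m}$. In situation {\rm(I)}, $\Omega_{\Gamma,\bd}(x)=\Omega'_{\Gamma,\bd}(\phi x)$. In situation {\rm(II)}, $\Omega_{\Gamma,\bd}(x)\in R_\Gamma$.
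\end{lemm}

\begin{proof}
The class of a disconnected graph is the tensor product of the classes of its components, so we may assume that $\Gamma$ is connected. Put $d=\sum d_v$. Choose vertices $v_1,\dots,v_s$, with repetitions allowed, and classes $D_1,\dots,D_s\in S^2$. Let $\Gamma^+$ be obtained by attaching, for each $j$, a new leg at $v_j$. Let $\pi$ forget the new legs on $\prod_v\bM_{g_v,m_v^+}$. By (G2) and (G3),
\begin{equation}\label{moment}
\pi_*\xi_{\Gamma^+}^*\Omega_{g,m+s,d}(x\otimes D_1\otimes\cdots\otimes D_s)
=\sum_{\sum e_v=d}\ \prod_{j=1}^se_{v_j}(D_j)\cdot\Omega_{\Gamma,\mathbf e}(x).
\end{equation}
The functions $\mathbf e\mapsto\prod_je_{v_j}(D_j)$ span the polynomial functions on $((S^2)\dual)^V$.

Only finitely many $\mathbf e$ with $\sum e_v=d$ have $\Omega_{\Gamma,\mathbf e}\ne0$, or $\Omega'_{\Gamma,\mathbf e}\ne0$ in situation (I). Choose a polynomial equal to $1$ at $\bd$ and to $0$ at all the other such $\mathbf e$. It expresses $\Omega_{\Gamma,\bd}(x)$ as a linear combination of left hand sides of \eqref{moment}. In situation (I), the same combination for $X'$ gives $\Omega'_{\Gamma,\bd}(\phi x)$, and the terms agree by \eqref{hyp}. In situation (II), every term lies in $R_\Gamma$.
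\end{proof}

\begin{lemm}\label{products}
In situation {\rm(I)}, $\phi$ extends to an isomorphism of graded rings $\phi:A\to A'$ preserving $\eta$. In both situations, Lemma \ref{separate} holds for all $x\in A^{\otimes m}$.
\end{lemm}

\begin{proof}
Let $\mathsf T(S)$ be the tensor algebra of $S$. The inclusion of $S$ and the map $\phi$ induce surjections $\mu:\mathsf T(S)\to A$ and $\mu':\mathsf T(S)\to A'$. By (G4) and \eqref{hyp}, with extra insertions of $1$ to ensure stability, we have $\int_X\mu(w)=\int_{X'}\mu'(w)$ for all $w$. Since $\eta$ is nondegenerate on $A$,
$$\ker\mu=\Bigl\{w\ \Big|\ \int_X\mu(w\otimes w')=0\ \text{ for all }w'\in\mathsf T(S)\Bigr\}.$$
The same holds for $\mu'$. Thus the kernels agree, which proves the first assertion.

For the second, we may assume that the insertion at each leg is a product $x_1\cdots x_k$ of homogeneous elements of $S$, with $k\ge1$. We replace that leg by an edge to a new vertex of genus zero and degree zero, with legs carrying $x_1,\dots,x_k,1$. By (G4), the class of the new graph is $\Omega_{\Gamma,\bd}(x)\otimes1\otimes\cdots\otimes1$. All its insertions lie in $S$, so Lemma \ref{separate} applies to it. We conclude by applying, at each new vertex, a linear form taking the value $1$ on the class $1$.
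\end{proof}

\subsection{Primitive edges}

We define $\Omega^P_{\Gamma,\bd}(x)$ by \eqref{graph}, with $\Delta_P$ in place of $\Delta$.

\begin{prop}\label{edges}
Let $a\in A^{\otimes m}$. In situation {\rm(I)}, $\Omega^P_{\Gamma,\bd}(a)=\Omega'^{P'}_{\Gamma,\bd}(\phi a)$. In situation {\rm(II)}, $\Omega^P_{\Gamma,\bd}(a)\in R_\Gamma$.
\end{prop}

\begin{proof}
For $F\subset\mathsf E$, let $\Gamma_F$ be obtained by cutting each edge of $F$ into two legs. It has the same vertices as $\Gamma$. Expanding $\Delta_P=\Delta-\Delta_A$ gives
$$\Omega^P_{\Gamma,\bd}(a)=\sum_{F\subset\mathsf E}(-1)^{|F|}\,\Omega_{\Gamma_F,\bd}\bigl(a\otimes\Delta_A^{\otimes F}\bigr).$$
All insertions on the right lie in $A$. In situation (I), $\phi$ is an isometry and so carries $\Delta_A$ to $\Delta_{A'}$. The Proposition follows from Lemma \ref{products}.
\end{proof}

\section{The primitive tensors}

We now view $P$ as an ordinary vector space with the nondegenerate $(-1)^n$-symmetric form $\eta$. We let $G$ be its isometry group, which is a full orthogonal or a symplectic group.

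\subsection{The tensors and their contractions}

\begin{defi}
A label is a tuple $\ell=(g,k,m,d,a,\lambda)$, where $m\ge1$, $2g-2+k+m>0$, $d\in(S^2)\dual$, $a$ is a tensor product of $k$ homogeneous elements of $A$, and $\lambda$ is a homogeneous linear form on $H^*(\bM_{g,k+m})$. Its tensor is the $m$-linear form on $P$ given by
$$T_\ell(p_1,\dots,p_m)=\lambda\bigl(\Omega_{g,k+m,d}(a\otimes p_1\otimes\cdots\otimes p_m)\bigr).$$
\end{defi}

By (G4), the form $\eta$ on $P$ is the tensor of a label with $(g,k,m,d)=(0,1,2,0)$ and $a=1$.

A \emph{partial contraction} of multilinear forms $T_1,\dots,T_s$ is obtained by choosing disjoint ordered pairs of slots of $T_1\otimes\cdots\otimes T_s$, inserting $\Delta_P$ in each pair, and ordering the remaining slots. If no slot remains, the result is a number, called a \emph{complete contraction}.

Consider a complete contraction $c$ of $T_{\ell_1},\dots,T_{\ell_s}$. It determines a stable graph $\Gamma$. The $j$-th vertex has genus $g_j$, degree $d_j$ and $k_j$ legs, and there is one edge for each pair of slots. We have
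\begin{equation}\label{contr}
c=\pm(\lambda_1\otimes\cdots\otimes\lambda_s)\bigl(\Omega^P_{\Gamma,\bd}(a_1\otimes\cdots\otimes a_s)\bigr).
\end{equation}
Indeed, after expanding $\Delta_P$ in a basis, the two sides agree term by term up to a Koszul sign. All elements of $P$ have degree $n$, so this sign is the same for all terms. It depends only on $n$, the pairs of slots, and the degrees of the $\lambda_j$ and of the factors of the $a_j$.

In situation (I), we let $T'_\ell$ be the tensor on $P'$ of the label $(g,k,m,d,\phi a,\lambda)$.

\begin{lemm}\label{same}
In situation {\rm(I)}, every complete contraction of $T_{\ell_1},\dots,T_{\ell_s}$ equals the corresponding contraction of $T'_{\ell_1},\dots,T'_{\ell_s}$. Moreover, $\dim P=\dim P'$.
\end{lemm}

\begin{proof}
The first assertion follows from \eqref{contr} and Proposition \ref{edges}. For the second, we apply it to the contraction of the two slots of $\eta$, which is $\pm\dim P$.
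\end{proof}

\subsection{Positivity}

Let $\{e_j\}$ be an $h$-orthonormal basis of $P$. For $m$-linear forms $T$ and $U$, we put
$$\langle T,U\rangle=\sum_{j_1,\dots,j_m}T(e_{j_1},\dots,e_{j_m})\,\overline{U(e_{j_1},\dots,e_{j_m})},$$
and we define the $m$-linear form $T^*$ by
$$T^*(p_1,\dots,p_m)=\overline{T(Jp_1,\dots,Jp_m)}.$$
Since $\{Je_j\}$ is also orthonormal, $\langle T^*,U^*\rangle=\overline{\langle T,U\rangle}$.

\begin{prop}\label{positive}
Let $\ell=(g,k,m,d,a,\lambda)$ be a label.
\begin{enumerate}
\item We have $T_\ell^*=T_{\ell^*}$, where $\ell^*=(g,k,m,d,J^{-1}a,\lambda^*)$ and $\lambda^*(u)=\overline{\lambda(Ju)}$.
\item The complete contraction that pairs the $j$-th slot of $T_\ell$ with the $j$-th slot of $T_{\ell^*}$, for every $j$, equals $\pm\langle T_\ell,T_\ell\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
We let $J$ act on tensor products factor by factor. By (G5), $\Omega_{g,k+m,d}$ commutes with conjugation and with $C$, hence with $J$. For $p\in P^{\otimes m}$ we get
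$$\overline{\lambda\bigl(\Omega_{g,k+m,d}(a\otimes Jp)\bigr)}
=\overline{\lambda\bigl(J\,\Omega_{g,k+m,d}(J^{-1}a\otimes p)\bigr)},$$
which is (1).

By \eqref{HR}, $\eta(e_i,Je_j)=\epsilon\,\delta_{ij}$. Thus $\Delta_P=\pm\sum_je_j\otimes Je_j$. The contraction in (2) is therefore
$$\pm\sum_{j_1,\dots,j_m}T_\ell(e_{j_1},\dots,e_{j_m})\,T_\ell^*(Je_{j_1},\dots,Je_{j_m}).$$
Since $J^2=(-1)^n$ on $P$, the last factor is $(-1)^{nm}\,\overline{T_\ell(e_{j_1},\dots,e_{j_m})}$. This gives (2).
\end{proof}

\subsection{Closed orbits}

We fix homogeneous bases of $A$ and of each $H^*(\bM_{g,m})\dual$. Let $\Lambda$ be a finite set of quadruples $(g,k,m,d)$. The \emph{packet} $t_\Lambda$ is the finite family of all $T_\ell$ such that $(g,k,m,d)\in\Lambda$, and $\lambda$ and the factors of $a$ are basis elements. It is a point of the $G$-module
$$V_\Lambda=\bigoplus_\ell(P\dual)^{\otimes m_\ell}.$$

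\begin{prop}\label{closed}
The orbit $G\cdot t_\Lambda$ is closed in $V_\Lambda$.
\end{prop}

\begin{proof}
Write $t=t_\Lambda=(T_\ell)$ and $t^*=(T_\ell^*)$. We first show that $(t,t^*)\in V_\Lambda\oplus V_\Lambda$ has a closed orbit.

By \eqref{HR}, the $h$-adjoint of $u\in G$ is $J^{-1}u^{-1}J$, which lies in $G$. Let $\zeta\in\Lie G$ be self-adjoint for $h$. Then
$$\epsilon\,\eta(x,J\zeta y)=h(x,\zeta y)=h(\zeta x,y)=-\epsilon\,\eta(x,\zeta Jy),$$
so $J\zeta=-\zeta J$. It follows that $(\zeta T)^*=-\zeta T^*$ for every multilinear form $T$. Since $\langle\zeta T,T\rangle$ is real, we obtain
$$\langle\zeta T,T\rangle+\langle\zeta T^*,T^*\rangle=0.$$
Summing over the packet, we see that $(t,t^*)$ satisfies the hypothesis of Lemma \ref{KN}. Hence its orbit is closed.

The tensor $T_\ell$ is linear in $\lambda$ and in each factor of $a$. By Proposition \ref{positive}(1), each $T_\ell^*$ is therefore a linear combination of members of the packet with the same number of slots. These linear combinations define a $G$-equivariant linear map $L:V_\Lambda\to V_\Lambda$ with $Lt=t^*$. The orbit of $t$ is the preimage of the orbit of $(t,t^*)$ under $w\mapsto(w,Lw)$. So it is closed.
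\end{proof}

\section{Reconstruction of the Gromov--Witten classes}

\subsection{Tautological classes}

Theorem \ref{taut} is the following statement for the system of tautological rings.

\begin{prop}
In situation {\rm(II)}, $\Omega_{g,m,\beta}(x)\in R_{g,m}$ for all $\beta$ and all $x\in H^*(X)^{\otimes m}$.
\end{prop}

\begin{proof}
Let $\ell=(g,k,m,d,a,\lambda)$ be a label such that $\lambda$ vanishes on $R_{g,k+m}$. Let $\Gamma$ consist of two vertices joined by $m$ edges, each vertex having genus $g$ and $k$ legs. By Proposition \ref{positive} and \eqref{contr},
$$\langle T_\ell,T_\ell\rangle=\pm(\lambda\otimes\lambda^*)\bigl(\Omega^P_{\Gamma,(d,d)}(a\otimes J^{-1}a)\bigr).$$
By Proposition \ref{edges}, the class on the right lies in $R_{g,k+m}\otimes R_{g,k+m}$. Thus the right hand side is zero, and $T_\ell=0$.

As $R_{g,k+m}$ is graded, it is cut out by homogeneous forms. We conclude that $\Omega_{g,k+m,d}(A^{\otimes k}\otimes P^{\otimes m})\subset R_{g,k+m}$ for $m\ge1$. For $m=0$ this is Lemma \ref{products}, applied to a graph with one vertex and no edge. By Lemma \ref{decomp} and (G1), the whole image of each $\Omega_{g,m,d}$ lies in $R_{g,m}$.

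It remains to separate the curve classes. For $D_1,\dots,D_s\in H^2(X)$, (G3) gives
\begin{equation}\label{refine}
\pi_*\Omega_{g,m+s,d}(x\otimes D_1\otimes\cdots\otimes D_s)=\sum_{\beta|_{S^2}=d}\ \prod_{j=1}^s\beta(D_j)\cdot\Omega_{g,m,\beta}(x).
\end{equation}
The sum is finite. By polynomial interpolation on $H^2(X)\dual$, each $\Omega_{g,m,\beta}(x)$ is a linear combination of left hand sides of \eqref{refine}, and these lie in $R_{g,m}$.
\end{proof}

\subsection{The symmetry group}

Let $G_X\subset G$ be the group of those $u$ for which $\mathrm{id}_A\oplus u$ preserves every $\Omega_{g,m,d}$. By deformation invariance, it contains the restriction to $P$ of each monodromy transformation that fixes $S$ pointwise. In the setting of \cite[Theorem A]{ABPZ}, $G_X$ is all of $G$. In general we have the following.

\begin{theo}\label{group}
The group $G_X$ is reductive. A multilinear form on $P$ is $G_X$-invariant if and only if it is a linear combination of partial contractions of the tensors $T_\ell$.
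\end{theo}

\begin{proof}
The group $G_X$ is the intersection of the stabilizers of all packets. Since $G$ is Noetherian, it is the stabilizer of a single packet $t=t_\Lambda$. By Proposition \ref{closed}, $G/G_X\cong G\cdot t$ is closed in $V_\Lambda$. So $G_X$ is reductive, by Lemma \ref{GIT}.

Partial contractions of the $T_\ell$ are clearly $G_X$-invariant. Conversely, let $U\in(P\dual)^{\otimes l}$ be $G_X$-invariant. Then $u\cdot t\mapsto u\cdot U$ is an equivariant morphism on the closed orbit $G\cdot t$. By Lemma \ref{GIT}, it extends to an equivariant polynomial map $V_\Lambda\to(P\dual)^{\otimes l}$. We evaluate at $t$ and apply Lemma \ref{FFT}, recalling that $\eta$ is one of the $T_\ell$.
\end{proof}

\subsection{The comparison}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{products}, $\phi$ extends to $A\to A'$. We use the image under $\phi$ of our basis of $A$ to form the packets $t'_\Lambda$ of $X'$. By Lemma \ref{same}, $P$ and $P'$ have the same dimension. Hence the variety $I$ of isometries $P\to P'$ is nonempty. For each $\Lambda$, we define the closed subvariety
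$$I_\Lambda=\{\psi\in I\mid\psi^*t'_\Lambda=t_\Lambda\}.$$

We claim that $I_\Lambda$ is nonempty. Take any $\psi_0\in I$. By Lemmas \ref{same} and \ref{FFT}, every $G$-invariant polynomial on $V_\Lambda$ has the same value at $t_\Lambda$ and at $\psi_0^*t'_\Lambda$. By Proposition \ref{closed}, applied to $X$ and to $X'$ separately, both points have closed orbits. (For this reason $\phi$ need not commute with $J$.) By Lemma \ref{GIT}, the two orbits coincide, which proves the claim.

We have $I_\Lambda\cap I_{\Lambda'}=I_{\Lambda\cup\Lambda'}$. Since $I$ is Noetherian, some $I_\Lambda$ is contained in all the others. We choose a point $\psi$ in it, and put
$$\Phi=\phi\oplus\psi:A\oplus P\longrightarrow A'\oplus P'.$$
Then $\Omega_{g,k+m,d}(a\otimes p)=\Omega'_{g,k+m,d}(\Phi a\otimes\Phi p)$ for all $a\in A^{\otimes k}$ and $p\in P^{\otimes m}$. For $m\ge1$ this holds by the choice of $\psi$, and for $m=0$ by Lemma \ref{products}. By (G1), $\Phi$ matches all the maps $\Omega_{g,m,d}$.

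We now identify $H^2(X)$ with $H^2(X')$ by $\Phi$. The left hand sides of \eqref{refine} for $X$ and for $X'$ agree. Interpolating on the finite set of classes that contribute to either sum, we obtain $\Omega_{g,m,\beta}(x)=\Omega'_{g,m,\beta}(\Phi x)$. Finally, $\Phi$ preserves degrees and $1$, and by (G4) it preserves the form $\int xyz$. So it is an isomorphism of graded rings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-p}]
Let $\iota:X\to Y$ be the inclusion. By Sommese's theorem \cite[Theorem 7.1.1]{La}, $\iota^*:H^k(Y)\to H^k(X)$ is an isomorphism for $k<\dim X$. Hence $X$ is connected, and $S=\iota^*H^*(Y)$ is a Lefschetz subspace with $A=S$. The theorem of Chang--Li, in the generality of \cite{CJW,Pi}, states that
$$[\bM_{g,m}(Y,\gamma)^p]\virt_\sigma=(-1)^{r(1-g)+c_1(E)\cdot\gamma}\sum_{\iota_*\beta=\gamma}[\bM_{g,m}(X,\beta)]\virt.$$
We view $(S^2)\dual$ as a subspace of $H^2(Y)\dual$. Then $\Omega^p_{g,m,d}(y)=\Omega^X_{g,m,d}(\iota^*y)$ for $d\in(S^2)\dual$. By Lemma \ref{decomp}, the kernel of $\iota^*$ is the radical of the form $\Omega^p_{0,3,0}(1\otimes y\otimes y')$. Therefore the classes \eqref{pfield} determine $S$ together with the restrictions of all $\Omega^X_{g,m,d}$ to $S$. Theorem \ref{main} applies.
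\end{proof}

\subsection{On the hypotheses}

Condition (3) of Definition \ref{def-S} cannot be dropped. Let $B$ be an abelian surface and $B'$ a bielliptic surface, and put $X=B\times B$ and $X'=B\times B'$. The classes of $B$ vanish unless $g=0$ and $\beta=0$. The same holds for $X$ and $X'$, by the product formula \cite{Be2} and the absence of rational curves. So \eqref{hyp} holds on the spans of $1$ and an ample class, once $\phi$ is scaled to match the top self-intersections. But $b_1(X)=8$ and $b_1(X')=6$.

The gluing axioms alone do not give such a reconstruction either. Pandharipande and Zvonkine \cite{PZ} constructed cohomological field theories on the cohomology of a curve that take values in $H^0$ on the even part, and take non-tautological values on odd insertions. Proposition \ref{positive} is what excludes this behavior for projective varieties.

\section{Appendix}

We state the classical results of invariant theory used above.

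\subsection{Invariants of isometry groups}

Let $G$ be the full isometry group of a nondegenerate symmetric or alternating form $\eta$ on a finite dimensional complex vector space $P$. Let $V$ be a finite direct sum of modules $(P\dual)^{\otimes m}$.

\begin{lemm}\label{FFT}
The $G$-invariant polynomials on $V$ are spanned by the complete contractions of lists of components of $t\in V$, with repetitions allowed. The equivariant polynomial maps $V\to(P\dual)^{\otimes l}$ are spanned by the partial contractions of such components and copies of $\eta$.
\end{lemm}

\begin{proof}
We may assume that the map is homogeneous in each summand of $V$. By polarization, it is the restriction to the diagonal of an equivariant multilinear map. Identifying $P$ with $P\dual$ by $\eta$, such a map is an invariant element of a tensor power of $P$. By the first fundamental theorem \cite[Section 5.3.2]{GW}, these invariants are spanned by the products of copies of $\eta$ along pairings of the slots.
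\end{proof}

\subsection{Closed orbits}

\begin{lemm}[{\cite[Chapter 1]{MFK}, \cite{Ma}}]\label{GIT}
Let $V$ and $W$ be finite dimensional modules over a complex reductive group, not necessarily connected. Two closed orbits in $V$ on which all invariant polynomials agree are equal. An equivariant morphism from a closed orbit to $W$ extends to an equivariant polynomial map $V\to W$. The stabilizer of a point with closed orbit is reductive.
\end{lemm}

\begin{lemm}[Kempf--Ness \cite{KN}]\label{KN}
Let $P$ be a Hermitian vector space, and let $G\subset GL(P)$ be an algebraic subgroup stable under taking adjoints. Let $V$ be a finite direct sum of tensor powers of $P\dual$, with the induced metric. If $t\in V$ satisfies $\langle\zeta t,t\rangle=0$ for every self-adjoint $\zeta\in\Lie G$, then $G\cdot t$ is closed.
\end{lemm}

For disconnected $G$, the last statement follows from the connected case, since $G\cdot t$ is a finite union of translates of the orbit of the identity component.

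\end{document}
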